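\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{question}[lemma]{Question}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathfrak B}
\newcommand{\eps}{\varepsilon}
\newcommand{\ZZ}{\mathbf Z}
\newcommand{\ee}{\mathbf e}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title{Stable Blow-up without Symmetry for $C^{1,\alpha}$ Solutions to the Incompressible Euler Equations on $\R^3$}
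\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that, for every sufficiently small $\alpha>0$, the divergence-free fields in $C^{1,\alpha}\cap L^2(\R^3)$ whose Euler evolution becomes singular in finite time contain a non-empty open set. The perturbations are subject to no symmetry, no vanishing condition and no extra regularity. Throughout the open set, the maximum of the vorticity is comparable to $(T-t)^{-1}$. The proof treats a cascade of Kelvin waves as a control system and writes a stabilizing feedback law into the initial datum.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{The Euler equation}

We consider the incompressible Euler equation on $\R^3$,
\begin{equation}\label{E}
\partial_tu+u\cdot\nabla u+\nabla p=0,\qquad \dv u=0,\qquad u|_{t=0}=u_0 .
\end{equation}
Let $\mathcal X^\alpha$, $0<\alpha<1$, be the Banach space of divergence-free fields in $C^{1,\alpha}\cap L^2(\R^3)$. Each $u_0\in\mathcal X^\alpha$ generates a unique solution in this class on a maximal interval $[0,T)$. Its norm, and its $L^2$ distance to any other such solution, are controlled by the data and by $\int\|\nabla u\|_{L^\infty}dt$; see \cite{Chemin,MB}. Since the work of Elgindi \cite{Elgindi} we know that $T$ can be finite. This paper is about whether that is a robust feature of the equation or requires specially prepared data.

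\subsection{The vorticity equation}

The vorticity $\omega=\curl u$ satisfies $\partial_t\omega+u\cdot\nabla\omega=\omega\cdot\nabla u$. Equivalently, $\omega\circ\Phi=\nabla\Phi\,\omega_0$, where $\Phi$ is the flow map. This formula shows why stability is delicate. In the solution of \cite{Elgindi}, the vorticity vanishes at the singular point by symmetry, while horizontal material lines there are stretched by about $(T-t)^{-2}$. Any horizontal vorticity carried by that particle would outgrow the solution itself, which has size $(T-t)^{-1}$.

Elgindi, Ghoul and Masmoudi \cite{EGM} proved that this solution is stable under axi-symmetric perturbations that respect a reflection symmetry and vanish to high order at the singular point. They asked whether blow-up persists on a whole neighborhood of a datum, in a natural topology. The basic form of their question is the following.

\begin{question}\label{Q}
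Does the set of data that blow up in finite time have non-empty interior?
\end{question}

\subsection{Statement of the Main Theorem}

\begin{theorem}\label{Main}
There is $\alpha_0>0$ with the following property. For each $\alpha\in(0,\alpha_0)$ there are $u_*\in\mathcal X^\alpha$ and $\eps,C>0$ such that every $u_0\in\mathcal X^\alpha$ with $\|u_0-u_*\|_{\mathcal X^\alpha}<\eps$ has a finite lifespan $T$, and
\[
\|\omega(t)\|_{L^\infty}\ge\frac1{C(T-t)},\qquad \|\nabla u(t)\|_{L^\infty}\le\frac C{T-t},\qquad 0\le t<T .
\]
The field $u_*$ is smooth away from the origin and has compactly supported vorticity.
\end{theorem}

Any flow can be brought into the stable regime by a perturbation of arbitrarily small energy.

\begin{corollary}\label{Dense}
Let $\alpha<\alpha_0$, $0<\gamma<1$ and $T_0>0$. The $\mathcal X^\alpha$-interior of the set of data with lifespan less than $T_0$ is dense in $\mathcal X^\alpha$ for the norm of $C^\gamma\cap L^2$.
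\end{corollary}

\begin{remark}
The singularity is a new one, and we make no claim about general perturbations of the solution of \cite{Elgindi}. We do not compute $\alpha_0$. Smooth fields are not dense in $\mathcal X^\alpha$, so Theorem \ref{Main} does not answer Question \ref{Q} in the smooth class.
\end{remark}

\subsection{Discussion of the Result and its Proof}

We follow one particle and record the metric $g(t)=\nabla\Phi^\top\nabla\Phi$ along its path. We call the function $g(\cdot)$ the \emph{history}. The datum is switched on scale by scale, from large to small, as a parameter $s$ runs from $0$ to $\infty$. One unit of $s$ is spread over about $1/\alpha$ dyadic scales, so each new piece evolves as a Kelvin wave in an almost linear flow. To leading order the history obeys
\begin{equation}\label{Model}
\partial_sg=c(s)V_{\kappa(s)}(g),
\end{equation}
where $\kappa$ is the direction of the wave and $c$ is its amplitude. This is a control system on a space of functions of time, and choosing the control means choosing $u_*$.

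\subsubsection*{Feedback and modulation}

The control has to be fixed before the perturbation is known. However, $V_\kappa$ is nonlinear in $g$, so a fixed control defines a nonlinear map on histories. An exact transformation law for Kelvin waves lets us compute an infinite family of Lie brackets of the $V_\kappa$. With them we can prescribe the history, and we can also measure an error at one time and correct it at a later time. The result is a control with a trapping region around a discretely self-similar history. The blow-up time is the only modulation parameter.

\subsubsection*{Rough perturbations}

A perturbation in $C^{1,\alpha}$ may be as large as $\eps u_*$ at every scale. We must therefore bound its amplification by that of $u_*$, with no loss at all. We choose the history so that the vorticity of the particle points in the most stretched direction. This removes the instability described above. It also forces the most amplified waves to be exactly those from which $u_*$ is built.

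\subsection{Previous Works}

After \cite{Elgindi,EGM}, further $C^{1,\alpha}$ singularities were found by Chen and Hou \cite{CH1} in the presence of a boundary, by C\'ordoba, Mart\'inez-Zoroa and Zheng \cite{CMZ}, and by Elgindi and Pasqualotto \cite{EP}. Without swirl, the full range $\alpha<1/3$ was reached by Shkoller \cite{Shk}, Chen \cite{Chen}, Shao, Wei, Zhang and Zhang \cite{SWZZ}, and Bang and Cheskidov \cite{BC}. Chen and Hou \cite{CH2} proved blow-up from smooth data in a cylinder. All of these flows are axi-symmetric, and their stability statements hold within that class, in some cases with finite codimension.

Blow-up from smooth data without boundary or force was obtained by OpenAI \cite{OAI} on $\R^3$ (see also \cite{Zheng}) and by Alp\"oge, Buckmaster and Coiculescu \cite{ABC} on $\mathbb T^3$. There each wave is tuned to the flow created by the preceding ones, and stability is not asserted. Vasseur and Vishik \cite{VV} showed that a blow-up from smooth data is always linearly unstable, in the sense that the linearized evolution becomes unbounded. Our solutions also amplify short waves without bound, and that amplification drives the singularity. To our knowledge, no open set of blow-up data on $\R^3$ was previously known without a symmetry assumption.

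Several of our ingredients come from earlier work. The use of a small $\alpha$ to decouple scales is due to Elgindi \cite{Elgindi}. Cascades in which each scale amplifies the next go back to C\'ordoba and Mart\'inez-Zoroa \cite{CM}, and the idea of feeding a singularity with an instability appears in \cite{EP}. The wave equations are those of Craik and Criminale \cite{CC} and of geometric optics \cite{FV,LH}, and nested waves appear in \cite{FH,OAI,ABC}. Lie brackets were used to control forced fluid equations by Agrachev and Sarychev \cite{AS}. The detour in Step 2 of Lemma \ref{RankOne} is in the spirit of Coron's return method \cite{Coron}.

\subsection{Organization of the Paper}

Section \ref{Setup} sets up the problem and states the stability theorem. Section \ref{Linear} contains the linear estimates. Sections \ref{Control}--\ref{Bootstrap} concern only the model \eqref{Model}, and construct the control and its trapping region. Section \ref{Data} defines the initial data, and Section \ref{Final} shows that the Euler equation follows the model. The appendix collects the properties of our function spaces.

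\subsection{Notation}

\subsubsection*{Functions, variables, and parameters}

We write $x=(x_h,x_3)$ and identify $\R^2$ with the horizontal plane. The rotation of $\R^2$ by $\pi/2$ is $J$, and $Wx=e_3\times x$. A dot is a time derivative at a fixed label. The cut-off $\chi$ is smooth and radial, equals $1$ on $B_1$, and vanishes outside $B_2$. We set
\[
\sigma=100,\qquad L=L(t)=\max(1,-t),\qquad L'=L(t'),\qquad D(\Lambda)=\diag(\Lambda^{-1/2},\Lambda^{-1/2},\Lambda).
\]
The symbol $C_0$ denotes absolute \emph{exponents}, which may increase finitely many times. The parameter $\lambda$ is fixed and is at least $100$ times the largest of them. Constants in $\lesssim$ may depend on $\lambda$, on the admissibility constant $K$ below, and on objects already fixed. They never depend on $\alpha$, on $s$, or on the length of the time interval. Constants that depend on $\alpha$ are written $C_\alpha$.

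\subsubsection*{Norms and Operators}

We use the space $\B$ of functions of Dini mean oscillation:
\[
\|f\|_\B=\|f\|_{L^\infty}+\int_0^\infty\osc(f,r)\frac{dr}r,\qquad
\osc(f,r)^2=\sup_x\inf_c\frac1{|B_r|}\int_{B_r(x)}|f-c|^2 .
\]
Singular integrals act on $\B$ without the factor $1/\alpha$ that they cost in $C^\alpha$. For a ball $B$, the norm $\|f\|_{\B(B)}$ is the infimum of the norms of all extensions of $f|_B$. Finally,
\begin{gather*}
|f|_*=\sup\big\{\|\varphi\nabla f\|_\B:\ \varphi\in C_c^\infty(B_{1/4}),\ \|\varphi\|_{C^2}\le1\big\},\\
\|f\|_X=\|f\|_\B+\|f\|_{L^2}+|f|_*+\sup_{R\ge1}R\,\|(1-\chi(\cdot/R))f\|_\B,\qquad \mathcal R=\partial_3^2\Delta^{-1}.
\end{gather*}

\section{The Setup}\label{Setup}

\subsection{Lagrangian form}

From now on the initial time is $-4$, and the blow-up time will be close to $0$. We label particles so that $\Phi(a,-4)=A_{\rm in}a$ for a constant $A_{\rm in}\in SL_3(\R)$, and we set $A=\nabla\Phi$. Cauchy's form of \eqref{E} is
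\begin{equation}\label{Cauchy}
\sum_i\nabla\dot\Phi_i\times\nabla\Phi_i=\Omega,\qquad\det A=1 .
\end{equation}
Here $\Omega=\curl v$ with $v(a)=A_{\rm in}^\top u_0(A_{\rm in}a)$, and $\omega\circ\Phi=A\Omega$. We call $v$ the \emph{Lagrangian datum}. Any $v\in C^{1,\alpha}\cap L^2$ is allowed, because the Leray projection does not change $\Omega$.

If $\Omega$ is varied by $F$, the variation $Z$ of $\Phi$ vanishes initially and solves $\mathcal L(Z,0)=(F,0)$, where
\begin{equation}\label{Lin}
\mathcal L(Z,\pi)=\Big(\sum_i(\nabla\dot Z_i\times\nabla\Phi_i+\nabla\dot\Phi_i\times\nabla Z_i)+(A^\top A)^{-1}\nabla\pi,\ \ \partial_t\tr(A^{-1}\nabla Z)\Big).
\end{equation}
The auxiliary scalar $\pi$ allows sources that are not divergence-free. The expression \eqref{Lin} is linear in
\[
\ZZ=(\nabla Z,\nabla\dot Z,\nabla\pi),
\]
with coefficients that are polynomials in $A$ and $\dot A$. In the variable $x=\Phi(a,t)$, the system $\mathcal L(Z,\pi)=(F_1,F_2)$ reads
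\begin{equation}\label{Eul}
(\curl_x\dot Z+\nabla_x\pi,\ \dv_x\dot Z)=(AF_1,F_2)+\mathcal Q(\nabla u,\nabla_xZ),
\end{equation}
with $\mathcal Q$ bilinear. The left side is elliptic with constant coefficients. We always solve with $Z=0$ at the initial time.

The same ellipticity turns \eqref{Cauchy} into an analytic ODE for $A-A_{\rm in}$ in $C^\alpha\cap L^q$, where $q$ is so large that $\nabla\mathcal X^\alpha\subset L^q$. This gives two classical facts: existence on a compact time interval is an open condition on the datum, and $A$ depends smoothly on the datum.

\subsection{Self-similar variables}

Given $T\in\R$, $\Lambda\ge1$, $\rho>0$ and $N\in SL_3(\R)$, the change of variables
\begin{equation}\label{Scale}
y=\rho^{-1}D(\Lambda)N^{-1}a,\qquad t\mapsto\Lambda(t-T),\qquad\Phi\mapsto\Phi/\rho
\end{equation}
preserves \eqref{Cauchy}. It replaces $A$ by $AND(\Lambda)^{-1}$, and $\Omega$ by $\diag(\Lambda^{-3/2},\Lambda^{-3/2},1)N^{-1}\Omega$.

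\subsection{Histories and Kelvin waves}

Suppose that $\Omega(0)=e_3$. Then the matrix $A=A(0,t)$ satisfies
\begin{equation}\label{Center}
A^\top\dot A-\dot A^\top A=W .
\end{equation}
Every $C^1$ curve $g$ of positive symmetric matrices with determinant one equals $A^\top A$ for such an $A$, which is unique up to a constant rotation. A variation $\delta A=AY$ preserves \eqref{Center} exactly when $g\dot Y+WY$ is symmetric.

A \emph{history} is such a curve $g$ on an interval $[t_-,t_+]$, together with a vector $P^{\rm in}\in\R^2\setminus\{0\}$. For $\kappa\in\R^2$ let $k=(\kappa,1)$. The \emph{Kelvin wave} $p_\kappa=(P_\kappa,-\kappa\cdot P_\kappa)\in k^\perp$ and the scalar $m_\kappa$ are defined by
\begin{equation}\label{Kelvin}
g\dot p_\kappa+Wp_\kappa=m_\kappa k,\qquad P_\kappa(t_-)=P^{\rm in}.
\end{equation}
Let $h_\kappa$ be the restriction of $g$ to $k^\perp$, written in the coordinate $P$. Then \eqref{Kelvin} is equivalent to
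\begin{equation}\label{Canon}
h_\kappa\dot P_\kappa=-JP_\kappa .
\end{equation}
In particular $h_\kappa(P_\kappa,\dot P_\kappa)=0$, and $P_\kappa$ turns clockwise. The vector fields in \eqref{Model} are
\[
V_\kappa(g)=Y^\top g+gY,\qquad Y=p_\kappa\otimes k .
\]

The rescaling of a history is $g^{T,\Lambda}(t)=D(\Lambda)^{-1}g(T+t/\Lambda)D(\Lambda)^{-1}$, with initial vector $\Lambda^{-\lambda}P^{\rm in}$. Its wave with $\kappa=0$ is $\Lambda^{-\lambda}P_0(T+t/\Lambda)$.

\begin{definition}
A history with $t_-\le-1$ and $0\le t_+\le1$ is \emph{$K$-admissible} if
\[
K^{-1}\le D(L)gD(L)\le K,\qquad L|D(L)\dot gD(L)|\le K,\qquad K^{-1}\le L^\lambda|P_0|\le K .
\]
We measure a variation $\gamma$ of $g$ by $\|\gamma\|_j=\sup_tL^j\big(|D(L)\gamma D(L)|+L|D(L)\dot\gamma D(L)|\big)$, for $j=0,1$.
\end{definition}

\subsection{The reference history}\label{Ref}

By \eqref{Canon}, a smooth history is uniquely determined by three free data: a curve $P_0$ with strictly negative angular velocity, the positive function $\det h_0$, and the pair $(g_{13},g_{23})$.

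Fix a constant metric $g_*$ such that $h_0$ is a multiple of the identity, $(g_{13},g_{23})\neq0$, and $g_{33}=\beta^2$. Here $\beta$ is a small absolute constant. This history is a rigid rotation with vorticity of size $\beta$. Each $p_\kappa$ moves uniformly on a $g_*$-circle, with angular speed $(k\cdot g_*^{-1}k)^{-1/2}\le\beta$.

Fix also a divergence-free $u^\flat\in C_c^\infty$ with $\curl u^\flat(0)\neq0$. Choose $A^\flat\in SL_3$ conformal on the horizontal plane, with $A^\flat e_3=\curl u^\flat(0)$. We take $u^\flat$ so small that its solution exists on $[-4,1]$, and that the wave $P_0$ of its history $g^\flat$ turns by an angle less than $1$. We take $P^{\rm in}$ small.

Extend this arc to a smooth embedded clockwise spiral $\mathcal S$. We require that $\mathcal S$ runs along half of the unit circle and that, from the start of this half circle on, it is invariant under multiplication by $\sigma^\lambda$. Parametrize $\mathcal S$ by $[-4,0)$ and choose the other free data so as to obtain a smooth history $g^\infty$ with the following properties:
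\begin{itemize}
\item $g^\infty=g^\flat$ near $t=-4$;
\item $g^\infty=g_*$ on $[-2,-\frac12]$, and $P_0(-2)$ is the start of the half circle;
\item $(g^\infty)^{0,\sigma}=g^\infty$ and $P_0(t/\sigma)=\sigma^\lambda P_0(t)$ on $[-2,0)$.
\end{itemize}
Along this history the vorticity has size $(g^\infty_{33})^{1/2}\approx1/|t|$.

\subsection{Stability Theorem}

\begin{theorem}\label{Stab}
For each small $\alpha$ there are $u_*\in\mathcal X^\alpha$, smooth away from $0$ and with compactly supported vorticity, and $\eps>0$ such that the following holds. Suppose that $w\in\mathcal X^\alpha$ and
\[
\|\nabla w\|_\B+[\nabla w]_{C^\alpha}<\eps .
\]
Then the solution with $u(-4)=u_*+w$ exists on $[-4,T)$ for some $|T|<1$, and $\|\nabla u(t)\|_{L^\infty}\lesssim(T-t)^{-1}$. Along the particle that starts at the origin, $|\omega|\approx(T-t)^{-1}$.
\end{theorem}

Theorem \ref{Main} follows, since $\|\nabla w\|_\B\le C_\alpha\|w\|_{\mathcal X^\alpha}$. For Corollary \ref{Dense}, consider $u_0+\mu\rho\,u_*(\cdot/\rho)$ with $\rho\le1$. This is a rescaling of $u_*+w$, where $w=u_0(\rho\,\cdot)/(\mu\rho)$. Since $\B$ is invariant under dilations, Theorem \ref{Stab} applies once $\mu$ is large, and the lifespan is at most $5/\mu$. Now let $\rho\to0$.

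\section{Linear Estimates}\label{Linear}

\subsection{Growth of Kelvin waves}

\begin{lemma}\label{Waves}
Let $g$ be $K$-admissible, let $t'\le t$, and let $\mathcal U_\kappa(t,t')$ be the propagator of \eqref{Canon}.
\begin{enumerate}
\item[(a)] If $|\kappa|\le L^{3/2}$, then $|\partial_\kappa^j\mathcal U_\kappa(t,t')|\lesssim_j(L'/L)^\lambda$.
\item[(b)] If $|\kappa|\ge L'^{3/2}$, then every solution satisfies $|p(t)|\lesssim L'^{C_0}|p(t')|$.
\item[(c)] For bounded $\kappa$ we have $|P_\kappa|\approx L^{-\lambda}$, and $V_\kappa(g)$ is smooth in $(\kappa,g)$ for the norm $\|\cdot\|_1$, with bounds independent of $t_\pm$. A small change $\gamma$ of $g$ changes $P_0$ by $O(L^{-\lambda-1}\|\gamma\|_1)$, so the new history is $2K$-admissible.
\end{enumerate}
\end{lemma}

\begin{proof}
The matrix $B_\kappa=-h_\kappa^{-1}J$ is trace-free and of size $O(1/L)$. For $\kappa=0$, write a solution as $c_1P_0+c_2JP_0/|P_0|^2$. The Wronskian $c_2$ is constant, and $|\dot c_1|\lesssim L^{2\lambda-1}|c_2|$. Hence $|\mathcal U_0|\lesssim(L'/L)^\lambda$. Where $|\kappa|\le L^{3/2}$, admissibility gives
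\[
|B_\kappa-B_0|\lesssim|\kappa|L^{-5/2},\qquad|\partial_\kappa^jB_\kappa|\lesssim L^{-5/2}\quad(j\ge1).
\]
These functions have bounded time integrals over that range, so Duhamel's formula and Gronwall's inequality prove (a). Part (c) follows in the same way, because $\gamma$ changes $B_\kappa$ by $O(L^{-2}\|\gamma\|_1)$.

For (b), let $q=L^{3/2}/|\kappa|\le1$, and split $P$ into components parallel and orthogonal to $\kappa$. Then $h_\kappa(P,P)\approx L(q^{-2}P_\parallel^2+P_\perp^2)$, and therefore
\[
L|\dot P_\parallel|\lesssim q|P_\parallel|+q^2|P_\perp|,\qquad L|\dot P_\perp|\lesssim|P_\parallel|+q|P_\perp| .
\]
The function $q$ is non-increasing and $\int q\,dt/L\lesssim1$. Thus $|P_\parallel|+q|P_\perp|$ grows by at most a constant factor. This quantity is comparable to $L\,g(p,p)^{1/2}/|\kappa|$.
\end{proof}

We will also use Duhamel's formula in the form
\begin{equation}\label{Duh}
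P_\kappa(t)=P_0(t)+\int_{t_-}^t\mathcal U_0(t,t')(B_\kappa-B_0)(t')P_\kappa(t')\,dt' .
\end{equation}
It shows that the waves of $(g^\infty)^{0,\sigma^n}$ converge on $t\le-1$ as $n\to\infty$. Their limits $\bar P_\kappa$ satisfy $|\bar P_\kappa-\bar P_0|\lesssim|\kappa|L^{-\lambda-3/2}$ for $|\kappa|\le1$.

\subsection{The frozen operator}

Let $\mathcal L_g$ be the operator \eqref{Lin} with $A$ replaced by the matrix $A(t)$ of a $K$-admissible history. Write $L_-=L(t_-)$. Part (b) below is the estimate without loss: the factor $L_-^\lambda$ is exactly the total growth of $P_0$.

\begin{proposition}\label{Frozen}
(a) The solution of $\mathcal L_g(Z,\pi)=F$ satisfies
\[
\|\ZZ(t)\|_X\lesssim L^{C_0}\|F(t)\|_X+L^{-\lambda}\int_{t_-}^tL'^{\lambda+C_0}\|F(t')\|_X\,dt' .
\]
(b) If the source is $(F,0)$, with $F$ divergence-free and independent of time, then
\[
\|\ZZ(t)\|_X\lesssim L_-^\lambda L^{C_0-\lambda}\|\mathcal RF_h\|_X+L_-^{C_0}\|F\|_X .
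\]
\end{proposition}

\begin{proof}
Write $\hat Z(k,t)=A(t)p(k,t)$. The system becomes
\[
ik\times(g\dot p+Wp)+i\hat\pi g^{-1}k=\hat F_1,\qquad ik\cdot\dot p=\hat F_2 .
\]
Thus $\ZZ$ is obtained from $F$ by Fourier multipliers homogeneous of degree zero. By Lemma \ref{CZ} it suffices to bound ten derivatives of their symbols on $|k|=1$. There the system can be solved for $(\dot p,\hat\pi)$, and the coefficients and their $k$-derivatives are $O(L^{C_0})$.

When $F=0$ and $k\cdot p=0$ we recover \eqref{Canon}, with $\kappa=k_h/k_3$. Let $L_k=\max(1,|\kappa|^{2/3})$. Apply Lemma \ref{Waves}(a) while $L\ge L_k$ and Lemma \ref{Waves}(b) afterwards, and treat the conserved component $k\cdot p$ as a source. This bounds the propagator for $p$ by a constant times
\begin{equation}\label{Prop}
L'^{C_0}\Big(\frac{\max(L',L_k)}{\max(L,L_k)}\Big)^\lambda .
\end{equation}
The second factor is multiplicative over consecutive time intervals. Duhamel's formula therefore gives the same bound for the $k$-derivatives, with a larger $C_0$. This proves (a).

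For (b), split the symbol using $\chi(L_-^{3/2}k_3)$. On the support of this cut-off we have $L_k\gtrsim L_-$, so by \eqref{Prop} the contribution is $O(L_-^{C_0}\|F\|_X)$. On the remaining set $L_k\le L_-$, and
\begin{equation}\label{Hom}
p=\tilde p-\frac{\hat F}{ik_3},
\end{equation}
where $\tilde p\in k^\perp$ solves \eqref{Canon} with $\tilde P(t_-)=\hat F_h/(ik_3)$. The second term of \eqref{Hom} again contributes $O(L_-^{C_0}\|F\|_X)$.

The first term is a multiplier acting on $\widehat{\mathcal RF_h}=k_3^2\hat F_h$. To estimate it at a given $k$, let $L_*=\max(L,L_k)$ and fix $t_*\le t$ with $L(t_*)=L_*$. On $[t_-,t_*]$, Lemma \ref{Waves}(a) gives the factor $(L_-/L_*)^\lambda$, also for the $\kappa$-derivatives. On $[t_*,t]$, the bound \eqref{Prop} gives $L_*^{C_0}$. Negative powers of $k_3$, and derivatives of $\kappa$ and of the cut-off, also cost $L_*^{C_0}$. The symbol and its derivatives are therefore $O(L_-^\lambda L_*^{C_0-\lambda})$, and $L_*\ge L$.
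\end{proof}

\subsection{A crude estimate for the full operator}

\begin{lemma}\label{Crude}
Suppose that $\|\nabla u(t)\|_\B\le\Gamma/L$, and let $\tilde F=(AF_1,F_2)$. There is $\Gamma'\ge1$, depending only on $\Gamma$, such that the solution of $\mathcal L(Z,\pi)=(F_1,F_2)$ satisfies
\[
\|\nabla_x(Z,\dot Z,\pi)(t)\|_\B\le\Gamma'\Big(\|\tilde F(t)\|_\B+\int_{t_-}^t(L'/L)^{\Gamma'}\|\tilde F(t')\|_\B\,dt'\Big).
\]
Here all norms are taken in the variable $x$, and the source is also assumed to lie in $L^q$.
\end{lemma}

\begin{proof}
Divide time into $[-1,t_+]$ and dyadic intervals. On each of them the flow is bi-Lipschitz with constant $e^{C\Gamma}$. By \eqref{Eul} and Lemma \ref{CZ},
\[
\|\nabla_x(\dot Z,\pi)\|_\B\lesssim\|\tilde F\|_\B+\Gamma L^{-1}\|\nabla_xZ\|_\B .
\]
Along trajectories, $\frac d{dt}\nabla_xZ=\nabla_x\dot Z-\nabla_xZ\,\nabla u$. Gronwall's inequality and Lemma \ref{Alg} then lose a factor depending only on $\Gamma$ on each interval. The same argument in $L^q$ gives uniqueness.
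\end{proof}

\section{Controlling the History}\label{Control}

\subsection{Attainable vector fields}

A \emph{control} is a finite list of instructions of the form ``follow $V_{\kappa_i}$ for a time $c_i\in\R$''. The $c_i$ may be bounded functions of $P^{\rm in}$, but they do not depend on $g$.

Let $V$ be a vector field that is uniformly smooth in the sense of Lemma \ref{Waves}(c). We call $V$ \emph{attainable} if, for every $K$, every flow time and every $\epsilon>0$, there is one control with the following property. Whenever the trajectory of $V$ from $g$ stays $K$-admissible, the controlled trajectory from $g$ stays within $\epsilon$ of it and ends within $\epsilon$ of its endpoint, in the norm $\|\cdot\|_1$.

By the usual product formulas for flows, linear combinations and Lie brackets of attainable fields are attainable. The errors in these formulas depend only on bounds for finitely many derivatives, so they are uniform in $t_\pm$. By Gronwall's inequality, a uniformly smooth field that is a uniform limit of attainable fields is attainable. This applies in particular to the $\kappa$-derivatives of $V_\kappa$. Finally, the flow of a smoothly $s$-dependent attainable field is approximated by controls, by freezing it on short intervals.

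\subsection{An exact family of brackets}

Write $P=P_0$ and $m=m_0$. Given a function $\psi$ on $\R^2$, we define a trace-free matrix $Y(t)$ as follows. Its first two rows vanish at $t_-$, the matrix $\Sigma=g\dot Y+WY$ is symmetric, and for $i,j\in\{1,2\}$,
\begin{equation}\label{Vpsi}
Y_{3i}=-\partial_i\psi(P),\qquad
\Sigma_{ij}=\big(m\,\partial_{ij}\psi(P)\big)(t_-)+\int_{t_-}^t\dot m\,\partial_{ij}\psi(P)\,dt' .
\end{equation}
These conditions determine $Y$. Indeed, the formula for $\Sigma_{ij}$ is an equation $h_0\dot\Theta+J\Theta=(\text{known})$ for the upper left block $\Theta$ of $Y$. Then $Y_{33}=-\tr\Theta$. The relation $\Sigma_{i3}=\Sigma_{3i}$ is an equation of the same form for $(Y_{13},Y_{23})$. We set $V_{0,\psi}(g)=Y^\top g+gY$. An integration by parts in \eqref{Vpsi} shows that $g\mapsto Y$ is smooth from $C^0$ to $C^1$.

The point of this field is that it does nothing until $P(t)$ reaches the support of $\psi$. The wave $P$ serves as a clock.

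\begin{proposition}\label{Brackets}
If $\psi\in C_c^\infty(\R^2\setminus\{0\})$, then $V_{0,\psi}$ is attainable.
\end{proposition}

\begin{proof}
\emph{Step 1: two formulas for $m_\kappa$.} In proving identities we may assume that $g$ is smooth. Let $b=Ae_3$ and $\xi=A^{-\top}k$. Equation \eqref{Kelvin} says that $A\dot p+b\times Ap=m_\kappa\xi$, and also that $A^\top\frac d{dt}(Ap)-\dot A^\top Ap=m_\kappa k$. By \eqref{Center}, $\ddot AA^{-1}$ is symmetric. Differentiating the second form therefore gives $2\dot A\dot p+A\ddot p=\dot m_\kappa\xi$. Taking scalar products with $\xi$, we obtain
\begin{equation}\label{m}
m_\kappa=\frac{\xi\cdot(b\times Ap)}{|\xi|^2},\qquad\dot m_\kappa=-\frac{2\,\dot\xi\cdot A\dot p}{|\xi|^2}.
\end{equation}

\emph{Step 2: conjugation by $V_0$.} The field $V_0$ changes neither $h_0$ nor $P$. Its flow for time $\mu$ is therefore $A\mapsto AM$, where $M=I+\mu P\otimes e_3$. Put $c=\mu\kappa$ and $\vartheta(t)=1-c\cdot P(t)$. Pull back the field $V_\kappa/\vartheta(t_-)$ by this flow. The result is $Y^\top g+gY$, with
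\[
Y=M(p^\sharp\otimes k)M^{-1}-\mu\,\delta P\otimes e_3 .
\]
Here $(p^\sharp,P^\sharp,m^\sharp)$ is the wave of $AM$ with direction $\kappa$ and initial value $P^{\rm in}/\vartheta(t_-)$. The vector $\delta P$ is the induced variation of $P$, which vanishes at $t_-$.

The matrix $Y$ is trace-free. The matrix $\Sigma=g\dot Y+WY$ is symmetric, since each operation preserves \eqref{Center}. For $i,j\le2$ we have $AMe_i=Ae_i$ and $AYe_j=\kappa_jAMp^\sharp$. Hence
\begin{equation}\label{Sharp}
Y_{3i}=-(\kappa\cdot P^\sharp)\kappa_i,\qquad\Sigma_{ij}=m^\sharp\kappa_i\kappa_j .
\end{equation}
At $t_-$, the first two rows of $Y$ equal $P^{\rm in}\otimes(\kappa,\vartheta)$, which has degree one in $\kappa$.

\emph{Step 3: the transformation law.} We now regard $c$ and $\kappa$ as independent small parameters. Let $E=(Ae_1,Ae_2)$, and let $\xi=A^{-\top}e_3$. In the coordinate $P$, the restriction of $AM$ to $k^\perp$ is
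\[
E^\sharp=E(I-P\otimes c)-b\otimes\kappa .
\]
The corresponding normal $\xi^\sharp$ is the cross product of the columns of $E^\sharp$. So $P^\sharp$ is analytic in $(c,\kappa)$, and by \eqref{m} so is $\dot m^\sharp$. At $t_-$ we have $AMp^\sharp=EP-(\kappa\cdot P)b/\vartheta$ and $AMe_3=b+\mu EP$. Thus
\[
m^\sharp(t_-)=\frac{\xi^\sharp\cdot(b\times EP)}{\vartheta\,|\xi^\sharp|^2},
\]
which is analytic in $(c,\kappa)$ as well.

Now set $\kappa=0$. Then $\xi^\sharp=\vartheta\xi$, and a direct computation gives
\[
(I-P\otimes c)\frac d{dt}\frac P\vartheta=\frac{\dot P}\vartheta,\qquad(I-c\otimes P)JP=JP .
\]
So $P/\vartheta$ solves \eqref{Canon} for the metric $(E^\sharp)^\top E^\sharp$. Using \eqref{m} and $\xi\cdot E\dot P=0$, we conclude that at $\kappa=0$,
\begin{equation}\label{Darboux}
P^\sharp=P/\vartheta,\qquad\dot m^\sharp=\dot m/\vartheta^2,\qquad m^\sharp(t_-)=m(t_-)/\vartheta(t_-)^2 .
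\end{equation}

\emph{Step 4: Taylor coefficients.} Expand the pulled-back field in $(\mu,\kappa)$. Take the coefficient of $\mu^n$, and within it the part that is homogeneous of degree $n+2$ in $\kappa$. This is a combination of iterated brackets of $V_0$ with $\kappa$-derivatives of $V_\kappa$, with coefficients polynomial in $P^{\rm in}$. It is therefore attainable.

In \eqref{Sharp}, this coefficient picks out the terms of degree $n$ in $c$ of the functions \eqref{Darboux}. They are $(\kappa\cdot P)^nP$, $(n+1)(\kappa\cdot P)^n\dot m$, and the value at $t_-$ of $(n+1)(\kappa\cdot P)^nm$. This is exactly \eqref{Vpsi} for $\psi=(\kappa\cdot P)^{n+2}/(n+2)$, and the first two rows vanish at $t_-$ by Step 2. Such powers span the homogeneous polynomials. Hence $V_{0,\psi}$ is attainable for every polynomial $\psi=O(|P|^2)$.

If $\psi=O(|P|^5)$, the sources in \eqref{Vpsi} are $O(L^{-4\lambda+C_0})$. The equations for $Y$ have the propagator $\mathcal U_0$, so Lemma \ref{Waves} gives $\|V_{0,\psi}(g)\|_1\lesssim\|\psi\|_{C^5(B_K)}$. The proposition now follows from the Weierstrass theorem.
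\end{proof}

The change of labels $e_i\mapsto e_i-\kappa_ie_3$ fixes $e_3$ and $W$, and it translates the family of Kelvin waves by $\kappa$. It yields attainable fields $V_{\kappa,\psi}$, which use $P_\kappa$ as their clock.

\subsection{Prescribing the history}\label{Drive}

We use these fields in two settings. In the first, they act from the initial time $t_0=-4$. In the second, they act on the window
\[
\mathcal I=[-1,1/\sigma],\qquad t_0=-1,
\]
and the waves before $t_0$ are the $\bar P_\kappa$, or are close to them.

We call $\kappa$ \emph{good} for a smooth history if the arc $P_\kappa((t_0,t_+])$ is embedded and misses the closure of the earlier part of the curve. In all of our uses $P_0$ runs along $\mathcal S$, so every small $\kappa$ is good. Our functions $\psi$ will be supported near a compact part of the arc, and away from $0$ and from the earlier part.

In the second setting the fields then vanish before $t=-1$. They depend only on the \emph{state}, which consists of $g|_{\mathcal I}$ and finitely many of the vectors $P_\kappa(-1)$. Their flows are causal and commute with translations of time. We write $x_*$ for the state $(g_*,(\bar P_\kappa(-1))_\kappa)$.

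Let $\kappa$ be good, and let $\eta(t)\in\R^2$ be smooth and vanish near $t_0$. Choose $\psi$ to be affine on the normals to the arc, close to the arc, with $\nabla\psi(P_\kappa(t))=-\eta(t)$. Then $\nabla^2\psi(P_\kappa(t))$ is linear in $\dot\eta(t)$. Integrating by parts in \eqref{Vpsi} and solving for $Y$, we find
\begin{equation}\label{Lead}
V_{\kappa,\psi}(g)(t)=\mathcal E_\kappa(t)\eta(t)+(\text{a Volterra operator with smooth kernel, applied to }\eta).
\end{equation}
Here $\mathcal E_\kappa\eta=2gY$, where $Y$ solves the algebraic problem $\tr Y=0$, $Y_{3i}=\eta_i$ in the labels adapted to $\kappa$, with $gY$ symmetric and zero on $k^\perp\times k^\perp$. Thus $\mathcal E_\kappa$ is an isomorphism from $\R^2$ onto
\[
\{k\otimes z+z\otimes k:\ z\cdot g^{-1}k=0\}.
\]

For three small non-collinear values of $\kappa$, these spaces span all $g$-trace-free symmetric matrices. Indeed, in a $g$-orthonormal frame, a trace-free matrix orthogonal to all of them has three independent eigenvectors, no two of which are orthogonal. It is then scalar, hence zero.

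Using a smooth right inverse of the leading term and solving a Volterra equation, we can therefore write any smooth variation of $g$ that vanishes near $t_0$ as $\sum_{i=1}^3V_{\kappa_i,\psi_i}(g)$. The construction depends smoothly on parameters. Consequently, \emph{every smooth path of smooth histories that agree near $t_0$, and whose waves $P_0$ run along $\mathcal S$, is a trajectory of an $s$-dependent attainable field.} Any two such histories are joined by such a path: interpolate linearly the parametrizations of $\mathcal S$ and the other free data of Section \ref{Ref}. We obtain two maps.
\begin{itemize}
\item For any integer $n_0$, a map $\Psi_0$ on histories over $[-4,\sigma^{-n_0-1}]$. It sends $g^\flat$ to the history that equals $g^\infty$ up to time $-\sigma^{-n_0}$ and is constant afterwards.
\item A map $\Psi_1$ on states near $x_*$. It sends $x_*$ to the history $g^+$ that equals $g^\infty$ on $[-1,-1/\sigma]$ and $D(\sigma)g_*D(\sigma)$ on $[-2/\sigma,1/\sigma]$.
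\end{itemize}
After rescaling by $\sigma$, the history $g^+$ is again equal to $g_*$ on $\mathcal I$. Our next task is to make this cycle stable.

\section{Feedback}\label{Feedback}

For the history $g_*$, consider the linear forms $\gamma\mapsto\gamma(p_\kappa(t),\dot p_\kappa(t))$ on the five-dimensional space of trace-free matrices. The pair $(p_\kappa,\dot p_\kappa)$ is orthogonal and rotates uniformly in $k^\perp$. A trace-free $\gamma$ that is conformal on an open set of planes vanishes. So there are five small values of $\kappa$ for which these forms are independent at some choice of the five angles of rotation.

We perturb these values so that the five angular speeds are rationally independent. The determinant of the forms is then a non-zero analytic function of $t$. Hence \emph{the five forms are independent for all but finitely many $t\in\mathcal I$.}

Let $\mathcal K$ consist of these five values, the three values used in $\Psi_1$, and $0$. We write a variation of the state as $\delta=(\delta g,(\delta P_\kappa(-1))_{\kappa\in\mathcal K})$. Translation in time corresponds to
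\[
\ee=\big(0,(\dot P_\kappa(-1))_{\kappa\in\mathcal K}\big).
\]
A \emph{loop} is a finite composition of flows of sums and brackets of the fields $V_{\kappa,\psi}$ that fixes $x_*$, and whose derivative at $x_*$ does not involve $\delta P_\kappa(-1)$ for $\kappa\notin\mathcal K$.

\subsection{Measuring an error and acting on it}

\begin{lemma}\label{RankOne}
Let $-1<t_2<1/\sigma$. Let $\phi$ be a bounded linear functional on $H^1([-1,t_2])\times(\R^2)^{\mathcal K}$ with $\phi(\ee)=0$. Let $\gamma$ be a smooth trace-free variation supported in $(t_2,1/\sigma]$. Then $\delta\mapsto\delta+\phi(\delta)\gamma$ is a limit of derivatives of loops, in the operator norm of $C^1(\mathcal I)\times(\R^2)^{\mathcal K}$.
\end{lemma}

\begin{proof}
We have $\phi(\gamma)=0$, so composing such maps adds the functionals. Thus the functionals $\phi$ for which the conclusion holds for all $\gamma$ form a closed linear space $\mathcal O$.

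\emph{Step 1: displacement of a clock curve.} Let $\kappa\in\mathcal K$. Since $(g_{13},g_{23})\ne0$ and $\kappa$ is small, we have $\xi\times b\neq0$. By \eqref{m}, $m_\kappa$ is then a non-constant sinusoid. Fix $t_1\in(-1,t_2)$ with $\dot m_\kappa(t_1)\ne0$, and let $\nu(t)$ be the unit normal to the curve $P_\kappa$. We claim that $\mathcal O$ contains
\begin{equation}\label{Obs}
\phi(\delta)=\nu(t_1)\cdot\delta P_\kappa(t_1).
\end{equation}

Let $V=V_{\kappa,\psi}$, where $\psi=f(t)d^3/6$ near the curve. Here $d$ is the signed distance to the curve, $t$ is the parameter of the nearest point, and $f$ is supported near $t_1$. If $g$ is near $g_*$ and equal to it up to time $t_2$, then $V(g)=0$ and
\[
DV(g)\delta=\int f\,\dot m_\kappa\,(\nu\cdot\delta P_\kappa)(t')\;U_{t'}(g)\,dt' .
\]
The field $U_{t'}$ is defined like $V_{\kappa,\psi}$, with \eqref{Vpsi} replaced by $Y_{3i}=0$ and $\Sigma_{ij}=\nu_i(t')\nu_j(t')\mathbf 1_{t>t'}$.

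Let $V'$ be a finite sum of fields $V_{\kappa',\psi'}$ that act only after $t_2$. The bracket $[V,V']=DV'\,V-DV\,V'$ vanishes at $x_*$. Its derivative there is the last integral, with $U_{t'}$ replaced by $[U_{t'},V'](x_*)$. In particular the derivative has square zero, and it does not involve $\delta P_{\kappa'}(-1)$ for $\kappa'\neq\kappa$. Let $f\dot m_\kappa$ tend to the Dirac mass at $t_1$, and take the time-one flow of the bracket. The claim is then reduced to solving
\begin{equation}\label{Link}
[U,V'](x_*)=\gamma,\qquad U=U_{t_1}.
\end{equation}

Take $\psi'$ quadratic on the normals to the curve $P_{\kappa'}$. Then $H(t)=\nabla^2\psi'(P_{\kappa'}(t))$ can be any smooth symmetric matrix function supported after $t_2$. Along the curve, $\nabla\psi'=\int H\dot P_{\kappa'}$, and $\nabla^3\psi'$ is linear in $\dot H$. Let $\delta P_{\kappa'}$ be the variation of the wave caused by $\delta g=U(g_*)$. Differentiating \eqref{Vpsi} and integrating by parts as in \eqref{Lead}, we get
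\[
[U,V_{\kappa',\psi'}](x_*)=-\mathcal E_{\kappa'}H\,\delta P_{\kappa'}+(\text{a Volterra operator with smooth kernel, applied to }H).
\]
By compactness, \eqref{Link} is thus solvable provided that each $t\in[t_2,1/\sigma]$ admits three small non-collinear $\kappa'$ with $\delta P_{\kappa'}(t)\ne0$.

To check this we work in a $g_*$-orthonormal frame, where $|W|=\beta$. Let $\hat k$ be the unit normal of $k^\perp$. After multiplying $U$ by a constant, $\Sigma$ restricts to $n\otimes n$ on $k^\perp$, for a unit vector $n\perp\hat k$. The equations for $Y$ then give
\[
U(t)=2(t-t_1)\big(n\otimes n-\hat k\otimes\hat k+O(\beta)\big),\qquad t\ge t_1 .
\]
For a unit vector $k'$, let $\Pi$ be the projection onto $k'^\perp$, and let $O(t)$ be the rotation of that plane which solves \eqref{Kelvin}. Then
\[
\delta p(t)=-\Xi(k',t)\,\dot p(t),\qquad\Xi(k',t)=\int_{t_1}^tO(t-t')\,\Pi U(t')\Pi\,O(t'-t)\,dt' .
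\]
The determinant of $\Xi$ on $k'^\perp$ is real analytic in $k'\in S^2$. At $k'=n\times\hat k$ it equals $-(t-t_1)^4(1+O(\beta))$. So it is non-zero on a dense open set, which proves the claim.

\emph{Step 2: a detour.} The conditions used in Step 1 are open. The argument therefore applies at all times near $t_1$, and at all smooth histories $C^1$-close to $g_*$. Let $\Theta_\epsilon$ be the flow of a field $V_{0,\psi}$ for a small time $\epsilon$. We may apply $\Theta_\epsilon$, then the construction of Step 1 at $\Theta_\epsilon(x_*)$, and then $\Theta_{-\epsilon}$. This is a loop. The derivative $D\Theta_\epsilon$ is a bijection on smooth variations supported after $t_2$. Hence $\mathcal O$ also contains $\phi\circ D\Theta_\epsilon$, where $\phi$ is the functional \eqref{Obs} of the history $\Theta_\epsilon(x_*)$. All of these functionals vanish on $\ee$.

\emph{Step 3: only $\ee$ escapes detection.} Suppose that all the functionals above vanish on $\delta$. By the Hahn--Banach theorem, it suffices to show that $\delta\in\R\ee$.

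If $\delta P_\kappa=\theta_\kappa(t)\dot P_\kappa$ on an interval, then linearizing \eqref{Canon} gives
\begin{equation}\label{Tangent}
(\delta h_\kappa-\theta_\kappa\dot h_\kappa+\dot\theta_\kappa h_\kappa)\dot P_\kappa=0,\qquad\text{and hence}\qquad(\delta g-\theta_\kappa\dot g)(p_\kappa,\dot p_\kappa)=0 .
\end{equation}
For the history $g_*$, this holds on $[-1,t_2]$ for every $\kappa\in\mathcal K$. Since $\dot g_*=0$, the independence of the five forms gives $\delta g=0$. Then each $\theta_\kappa$ is constant. After subtracting a multiple of $\ee$ we have $\theta_0=0$. Since $\Theta_\epsilon$ depends only on $g$ and $P_0$, it follows that $D\Theta_\epsilon\delta=\delta$ up to time $t_2$.

Let $\kappa\in\mathcal K\setminus\{0\}$, and let $t_1$ be as in Step 1. Write $p=p_\kappa(t_1)$ and $\dot p=\dot p_\kappa(t_1)$. The vector $p_3\dot p+\dot p_3p$ is non-zero and lies in $k^\perp$, so it is not parallel to $g_*^{-1}e_3$. Hence there is $z\perp g_*^{-1}e_3$ with $(e_3\otimes z+z\otimes e_3)(p,\dot p)\ne0$. In \eqref{Lead}, take $\eta$ uniformly small, with $\mathcal E_0\dot\eta(t_1)=e_3\otimes z+z\otimes e_3$. For small $\epsilon\ne0$, the history $\Theta_\epsilon(x_*)$ then has $\dot g(p_\kappa,\dot p_\kappa)\ne0$ near $t_1$.

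For this history, \eqref{Tangent} forces $\delta P_\kappa=0$ near $t_1$. Since $\delta g=0$, the variation $\delta P_\kappa$ solves a homogeneous linear ODE. So $\delta P_\kappa(-1)=0$.
\end{proof}

\subsection{The stabilized cycle}

Since $g\mapsto Y$ gains one derivative, the derivative of $\Psi_1$ at $x_*$ has the form
\[
D\Psi_1\delta=G^\top\delta g\,G+\mathcal C\delta .
\]
Here $G(t)$ is smooth and $G^\top g_*G=g^+$. The operator $\mathcal C$ is causal and bounded from $C^0\times(\R^2)^{\mathcal K}$ to $C^1$, and its output vanishes near $t=-1$.

We now write down the derivative that we want. Define the time shift
\[
\theta(\delta)=\delta P_0(-1)\cdot\dot P_0(-1)/|\dot P_0(-1)|^2 .
\]
The source $-h_0^{-1}\delta h_0\dot P_0$ in the linearization of \eqref{Canon} can be chosen freely. So there is a linear map $\mathbf a$, from $\R^2$ to smooth variations supported in $(-1,-\frac12)$, such that $\delta g=\mathbf a(z)$ steers $\delta P_0$ from $z$ to $0$. Let $\chi_1$ be smooth, vanish near $-1$, and equal $1$ for $t\ge-\frac12$. Let $\varrho_\Delta$ be a mollifier in time, supported in $[\Delta,2\Delta]$. Set
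\[
\mathcal M\delta=G^\top(\delta g-\chi_1\,\varrho_\Delta*\delta g)\,G+\mathbf a\big(\delta P_0(-1)-\theta(\delta)\dot P_0(-1)\big).
\]

We measure matrices with respect to $g_*$. On $[-2/\sigma,1/\sigma]$ the matrix $GD(\sigma)^{-1}$ is $g_*$-orthogonal, and rescaling divides time derivatives by $\sigma$. For a small $\Delta$, which we now fix, we therefore have:
\begin{itemize}
\item[(M1)] The restriction of $\mathcal M\delta$ to $[-2/\sigma,1/\sigma]$, rescaled by $\sigma$, has $C^1$ norm at most $\frac1{10}\|\delta g\|_{C^1}$.
\item[(M2)] If $g^+$ is varied by $\theta\dot g^++\mathcal M\delta$, then $|\delta P_0-\theta\dot P_0|\le C_1\|\delta g\|_{C^1}$ for $t\ge-\frac12$.
\end{itemize}

\begin{proposition}\label{Cycle}
For every $\epsilon>0$ there is a loop such that the map $\Psi$, obtained by applying this loop and then $\Psi_1$, satisfies
\[
\Psi(x_*)=g^+,\qquad\|D\Psi\,\delta-\theta(\delta)\dot g^+-\mathcal M\delta\|_{C^1}\le\epsilon\|\delta\| .
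\]
\end{proposition}

\begin{proof}
Define a variation $\mathcal T\delta$ of $g$ by $D\Psi_1(\delta+\mathcal T\delta)=\theta(\delta)\dot g^++\mathcal M\delta$. The terms $G^\top\delta g\,G$ on the two sides cancel. The inverse of $D\Psi_1$ is the derivative of the reversed flow, so it is causal and bounded on $C^1$. Thus $\mathcal T$ is causal and bounded from $C^0\times(\R^2)^{\mathcal K}$ to $C^1$, and its output vanishes near $-1$. Also $\mathcal T\ee=0$, because $D\Psi_1\ee=\dot g^+$ and $\mathcal M\ee=0$.

In particular $\mathcal T$ is compact on $C^1\times(\R^2)^{\mathcal K}$. Hence $\varrho_{\Delta'}*\mathcal T\to\mathcal T$ in norm as $\Delta'\to0$. Replacing the convolution by a Riemann sum, we approximate $\mathcal T$ by a finite sum $\sum_i\phi_i(\delta)\gamma_i$. Here $\phi_i(\delta)$ is a component of $(\mathcal T\delta)(t_i)$, and $\gamma_i$ is supported after $t_i$. The map $\delta\mapsto\delta+\sum_i\phi_i(\delta)\gamma_i$ is the composition of the maps $\delta\mapsto\delta+\phi_i(\delta)\gamma_i$, applied in order of decreasing $t_i$. Lemma \ref{RankOne} applies to each of them.
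\end{proof}

\section{The Bootstrap Regime}\label{Bootstrap}

We divide the $s$-axis into stages. The \emph{initial stage} is $[0,n_0]$, and it uses the original variables. For $n\ge n_0$, \emph{stage $n$} is $[n,n+1]$, and it uses the rescaled history $g_s^{T_n,\sigma^n}$. During stage $n$ we keep only the times $t\le T_n+\sigma^{-n-1}$. The initial stage uses the same time interval as stage $n_0$.

The modulation law is
\[
T_{n_0}=0,\qquad T_{n+1}=T_n-\sigma^{-n}\theta(\delta_n),
\]
where $\delta_n$ is the difference between the state of $g_n^{T_n,\sigma^n}$ and $x_*$.

\begin{definition}
A family $g_s$, $0\le s\le S$, with the initial vector $P^{\rm in}$ of Section \ref{Ref}, is an \emph{$\eta$-trajectory} if $\|g_0-g^\flat\|_{C^1}\le\eta$ and, in the variables of each stage,
\[
\|\partial_sg_s-c(s)V_{\kappa(s)}(g_s)\|_1\le\eta .
\]
\end{definition}

\begin{proposition}\label{Trap}
There exist $K$, $\eta>0$, $n_0$, a bounded piecewise constant function $c(s)$, and a piecewise constant function $\kappa(s)$ with finitely many values, such that the following holds. Along every $\eta$-trajectory, $|T_{n+1}-T_n|\le\sigma^{-n-2}$. If $S$ lies in stage $n$, then $g_s^{T_n,\sigma^s}$ is $K$-admissible for all $s\le S$. The same holds in the initial stage, with $n=n_0$.
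\end{proposition}

\begin{proof}
We take a control that approximates $\Psi_0$ in the initial stage, and one that approximates $\Psi$ in each later stage. By Section \ref{Control}, one finite list of directions serves for all $n$, with bounded amplitudes. We choose the constants in this order: $\epsilon$ in Proposition \ref{Cycle}, a radius $r$, the integer $n_0$, the controls, and $\eta$.

By Gronwall's inequality, the last two choices make the \emph{error of a stage} as small as we wish compared with $r$. By this we mean the $\|\cdot\|_1$-distance between the $\eta$-trajectory and the exact flows issued from the same history at the start of the stage.

We prove by induction that, in the variables of stage $n$,
\begin{equation}\label{Ind}
\|g_n-g_*\|_{C^1(\mathcal I)}\le r,\qquad|P_0(-1)-\bar P_0(-1)|\le(C_1+1)r,\qquad\sup_{|\kappa|\le1,\ t\le-1}|P_\kappa-\bar P_\kappa|\le C_2r .
\end{equation}
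The essential point is that $C_2$ will not depend on the loop.

Assume \eqref{Ind} up to $n$. For small $r$, the last bound keeps the earlier parts of the waves away from the supports of the functions $\psi$. So the exact flows act only on $\mathcal I$. By Proposition \ref{Cycle}, with $\theta=\theta(\delta_n)=O(r)$,
\begin{equation}\label{Out}
g_{n+1}=g^+(\cdot+\theta)+\mathcal M\delta_n+O(\epsilon C_2r)+o(r)\quad\text{in }C^1(\mathcal I).
\end{equation}
The term $o(r)$ contains the quadratic remainder and the error of the stage. The new time variable is $\sigma(t+\theta)$. If $\epsilon C_2$ is small, (M1) and (M2) give the first two bounds of \eqref{Ind} for $n+1$.

For the third bound, note that $\theta$ and $\mathcal M$ involve only $\delta g$ and $\delta P_0(-1)$. So \eqref{Out} shows that each stage $j\le n$ leaves $g$ and $P_0$ within $Cr$ of their reference values on its own window, with $C$ independent of $C_2$ and of the loop. A later stage $j'$ alters the times before its own window only through its error. Because of the weight in $\|\cdot\|_1$, and by Lemma \ref{Waves}(c), these alterations decay geometrically in $j'-j$. The same is true of the shifts $T_{j'+1}-T_{j'}$. Hence, in the variables of stage $n+1$ and for $t\le-1$,
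\[
\|g_{n+1}-(g^\infty)^{0,\sigma^{n+1}}\|_0\le C'r
\]
wherever both histories are defined, and their waves $P_0$ differ by at most $C'rL^{-\lambda}$. The constant $C'$ is again independent of $C_2$ and of the loop.

By Lemma \ref{Waves}(a) and Duhamel's formula, the propagators $\mathcal U_0$ of the two histories differ by $O\big(r(1+\log L')(L'/L)^\lambda\big)$. We insert this in \eqref{Duh}, where the factor $L'^{-5/2}$ absorbs the logarithm. This gives
\[
|P_\kappa-\bar P_\kappa|\le C''(r+\sigma^{-3n/2})\qquad\text{for }t\le-1 .
\]
We take $C_2=2C''$ and $n_0$ so large that $\sigma^{-n_0}\le r$. This closes the induction. The same estimate gives \eqref{Ind} for $n=n_0$, once the error of the initial stage is small.

Within a stage, the exact flows stay in a fixed bounded set of positive metrics on the window. Together with the bounds on earlier times and $|T_n-T_j|\lesssim r\sigma^{-j}$, this gives admissibility with a constant $K$ that is fixed before the controls are chosen.
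\end{proof}

\section{The Initial Data}\label{Data}

\subsection{Localized waves}

For a real even Schwartz function $f=\int\hat fe^{ik\cdot y}dk$, define the divergence-free field
\[
\zeta=P^{\rm in}\partial_3f-(P^{\rm in}\cdot\nabla_hf)e_3,\qquad\text{and note that}\qquad\partial_3\zeta=\curl(\zeta\times e_3).
\]
By \eqref{Hom}, the solution of $\mathcal L_g(Z,0)=(\partial_3\zeta,0)$ satisfies
\begin{equation}\label{Seed}
A^{-1}\nabla Z(0,t)+\nabla\zeta(0)=\int(-k_3^2\hat f)\;p_\kappa(t)\otimes(\kappa,1)\,dk,\qquad\kappa=k_h/k_3 .
\end{equation}
Given $\kappa_0$, let $-k_3^2\hat f$ be an approximate identity concentrated at $\pm(\kappa_0,1)$. Then approximate $f$ in the Schwartz topology by a compactly supported function. By Lemma \ref{Waves}(c) and Proposition \ref{Frozen}(b), the right side of \eqref{Seed} differs from $p_{\kappa_0}\otimes(\kappa_0,1)$ by an arbitrarily small multiple of $L^{C_0-\lambda}$. The same holds for its time derivative, uniformly over $2K$-admissible histories.

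For each of the finitely many values of $\kappa(s)$, we fix such an $f\in C_c^\infty$, so that the resulting error in $c(s)V_{\kappa(s)}$ is at most $\eta/2$. We let $\zeta_s$ be $c(s)$ times the corresponding field $\zeta$. It is formed in the variables of the current stage, and then rewritten in the variables with $\Lambda=\sigma^s$. The fields $\sigma^{s\lambda}\zeta_s$ form a bounded set in $C_c^\infty$, independent of $\alpha$.

\subsection{The datum $u_*$}

The \emph{variables of level $s$} are those of \eqref{Scale} with
\[
\Lambda=\sigma^s,\qquad\rho=\Lambda\ell_s,\qquad\ell_s=\alpha\Lambda^{-(\lambda-3/2)/\alpha},\qquad N=N_s .
\]
The matrix $N_s$ absorbs the constant term in \eqref{Seed}. It is defined by
\[
\partial_sN_s=N_sD(\Lambda)^{-1}\nabla\zeta_s(0)D(\Lambda),\qquad N_\infty=I .
\]
Thus $N_s-I=O(\Lambda^{3/2-\lambda})$, and the matrices $D(\Lambda)N_s^{\pm1}D(\Lambda)^{-1}$ are bounded.

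We write $y_s$ for the spatial variable of level $s$. For $s'\le s$ and small $\alpha$, the variable $y_{s'}$ is a scalar multiple of $Qy_s$, where
\begin{equation}\label{Nest}
Q=D(\sigma^{s'})N_{s'}^{-1}N_sD(\sigma^s)^{-1},\qquad|Q^{\pm1}|\le e^{C(s-s')},\qquad|y_{s'}|\le e^{-(s-s')/\alpha}|y_s| .
\end{equation}

Let $A_{\rm in}=A^\flat N_0^{-1}$, and let $v^\flat$ be the Lagrangian datum of $u^\flat$ in these labels. We define $u_*$ by the Lagrangian datum
\[
v_*=v^\flat+\int_0^\infty v_s\,ds,\qquad v_s(a)=\Lambda^{3/2}\ell_s\,N_s^{-\top}(\zeta_s\times e_3)(y_s).
\]
In the variables of level $s$, the field $\curl v_s$ is exactly $\partial_3\zeta_s$. We have $|\nabla^jv_s|\lesssim\ell_s^{1+\alpha-j}$, and the supports shrink to the origin. So $u_*\in\mathcal X^\alpha$ is smooth away from $0$ and has compactly supported vorticity. By the definition of $N_s$, the curl of $v^\flat+\int_0^sv_{s'}ds'$ at the origin is $N_se_3$.

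\subsection{The perturbation}

Let $w$ be as in Theorem \ref{Stab}, and put $z=A_{\rm in}^{-1}\curl(u_*+w)(0)=e_3+O(\eps)$. Define $\mathsf B\in SL_3$ by $\mathsf Be_3=z$ and $\mathsf Be_i=z_3^{-1/2}e_i$ for $i=1,2$. We label the perturbed solution using the initial matrix $A_{\rm in}\mathsf B$, and write its Lagrangian datum as $v_*+v'$. Then $\curl v'(0)=0$.

Because $\mathsf B$ is upper triangular, $D(\Lambda)\mathsf BD(\Lambda)^{-1}=I+O(\eps)$ uniformly in $\Lambda$. Hence
\[
|\nabla^j(\mathsf B^\top v_s(\mathsf B\,\cdot)-v_s)|\lesssim\eps\,\ell_s^{1+\alpha-j}.
\]
Integrating in $s$, we obtain $\|\nabla v'\|_\B+[\nabla v']_{C^\alpha}\le C_\alpha\eps$.

We switch $v'$ on gradually. It would not do simply to cut $v'$ off on the thin ellipsoid $\{|y_s|\le1\}$, since that is not a uniformly bounded operation on $C^{1,\alpha}$. Instead, let $\bar v_s$ be the mollification of $v'$ at scale $\ell_s$ by an even, compactly supported kernel, and set
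\[
v'_s=v'+\chi(y_s)(\bar v_s-v')-\tfrac12\chi(N_s^{-1}a/\ell_s)\,\curl\bar v_s(0)\times a .
\]
This field is smooth on $\{|y_s|<1\}$, and $\curl v'_s(0)=0$. It is bounded in $C^{1,\alpha}$ and tends to $v'$ in $L^2$ as $s\to\infty$.

\begin{lemma}\label{Pert}
Let $F'$ be $\partial_s\curl v'_s$, written in the variables of level $s$. Then $F'$ is supported in $\bar B_2$, and
\[
\|\mathcal RF'_h\|_X\le C_\alpha\eps\Lambda^{-\lambda},\qquad\|F'\|_X\le C_\alpha\eps\Lambda^{C_0-\lambda}.
\]
\end{lemma}

\begin{proof}
Use the variable $N_s^{-1}a/\ell_s=(\Lambda^{3/2}y_h,y_3)$. By the standard mollifier estimates, $\ell_s^{-1-\alpha}\partial_sv'_s$ is bounded by $C_\alpha\eps$ in $C^{1,\alpha}$ in this variable. It obeys the same bound in $C^4$ on $\{|y|\le1\}$, where $\partial_s\chi(y_s)=0$. Since $\ell_s^\alpha\approx\Lambda^{3/2-\lambda}$, we get
\[
F'(y)=\Lambda^{-\lambda}(G_h,\Lambda^{3/2}G_3)(\Lambda^{3/2}y_h,y_3),
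\]
with $G$ bounded by $C_\alpha\eps$ in $C^\alpha$, and in $C^3$ on that region. This gives the second estimate.

The function $f=\Lambda^\lambda F'_h/(C_\alpha\eps)$ is bounded and supported in $\bar B_2$. It is uniformly $C^\alpha$ in $y_3$, and $\partial_3^2f$ is bounded on $B_1$. The kernel of each Littlewood--Paley piece $\Delta_j\mathcal R$ has zero integral along vertical lines. Hence $\|\Delta_j\mathcal Rf\|_{L^\infty}\lesssim2^{-j\alpha}$, and $\mathcal Rf$ is bounded in $C^\alpha\cap L^2$. Outside $B_4$ we have $|\nabla^j\mathcal Rf|\lesssim|y|^{-3-j}$. Finally $\Delta\mathcal Rf=\partial_3^2f$, so $\mathcal Rf$ is bounded in $C^{1,1/2}(B_{1/2})$. These bounds control the norm of $X$.
\end{proof}

\section{Final Estimates}\label{Final}

Let $u^s$, with flow $\Phi^s$, be the Euler solution with initial matrix $A_{\rm in}\mathsf B$ and Lagrangian datum
\[
v^\flat+\int_0^sv_{s'}\,ds'+v'_s .
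\]
Let $g_s$ be the history of the matrix $\nabla\Phi^s(0,t)N_s$, which satisfies \eqref{Center}.

\begin{proposition}\label{PDE}
Let $\alpha$ be small, and then let $\eps$ be small. Let $S$ lie in stage $n$, or in the initial stage with $n=n_0$. Suppose that, for all $s\le S$, the solution $u^s$ exists on $[-4,T_n+\sigma^{-n-1}]$ and $g_s^{T_n,\sigma^s}$ is $2K$-admissible. Then $\|g_0-g^\flat\|_{C^1}\le\eta$, and the inequality that defines an $\eta$-trajectory holds in the current stage. Moreover, in the variables of level $s$ centered at $T_n$,
\begin{equation}\label{A}
\|\nabla u^s(t)\|_\B\le\Gamma/L .
\end{equation}
The constant $\Gamma$ and the thresholds for $\alpha$ and $\eps$ do not depend on $S$.
\end{proposition}

\begin{proof}
We choose $\Gamma$, $R_0$, $\alpha$ and $\eps$ in this order. Implicit constants depend on none of them. Let $\Gamma'$ be as in Lemma \ref{Crude}, and put $R=R(t)=R_0(2-t)^{\Gamma'}$. We run a continuity argument in $s$ for \eqref{A}, together with the bound
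\begin{equation}\label{Bb}
\|f-f(0)\|_{\B(B_{4R})}+|f|_*\le\alpha^{1/2}L^{-\lambda/2}\qquad\text{for }f=A(\cdot,t)\text{ and }f=\dot A(\cdot,t).
\end{equation}

We will use the following observation. For a cut-off $\varphi$, the locality of $\mathcal L$ gives
\begin{equation}\label{Comm}
\mathcal L(\varphi\partial_iZ,\varphi\partial_i\pi)=\varphi\partial_i\mathcal L(Z,\pi)+\big[(\nabla\varphi)\,\mathsf c-\varphi\partial_i\mathsf c\big]\ZZ,
\end{equation}
where $\mathsf c$ stands schematically for the coefficients of $\mathcal L$. With Lemma \ref{Crude}, this propagates interior regularity, and difference quotients justify its use. The datum of $u^s$ is smooth on $\{|y_s|<1\}$, so the quantities in \eqref{A} and \eqref{Bb} are finite and continuous in $s$.

\emph{Step 0: the level $s=0$.} The solution with datum $v^\flat$ and initial matrix $A_{\rm in}\mathsf B$ is smooth, with uniform bounds, and its history is within $O(\eps)$ of $g^\flat$. We add $v'_0$ along a straight segment. By Lemma \ref{Crude} and \eqref{Comm}, this changes $A$ and $\dot A$ by at most $C_\alpha\eps$, both in $\B$ and in $|\cdot|_*$. In particular $u^0$ exists, $\|\nabla u^0\|_\B\lesssim1$, and $\|g_0-g^\flat\|_{C^1}\le\eta$. The smooth parts of $A$ and $\dot A$ have $y_0$-gradients of size $O(\alpha)$, because $\ell_0=\alpha$.

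\emph{Step 1: the inner solution.} Assume \eqref{A} and \eqref{Bb} at level $s$. The derivative $Z=\partial_s\Phi^s$ solves
\[
\mathcal L(Z,0)=(F,0),\qquad F=\partial_3\zeta_s+F' .
\]
For large $R_0$, the source is supported in $B_{R_0}$. Let $Z^0$ solve the same problem for the frozen operator $\mathcal L_g$. Since $L_-\approx\Lambda$, Proposition \ref{Frozen}(b) and Lemma \ref{Pert} give
\begin{equation}\label{Z0}
\|\ZZ^0\|_X\lesssim L^{C_0-\lambda}.
\end{equation}
The part of $\ZZ^0$ that is due to $F'$ carries an extra factor $C_\alpha\eps$.

Consider the operator $\mathcal L_g+\chi(y/2R)(\mathcal L-\mathcal L_g)$, which agrees with $\mathcal L$ on $B_{2R}$. By \eqref{Bb} and Lemma \ref{Alg}, the second term acts on $\ZZ\in X$ with norm $O(\alpha^{1/2}L^{C_0-\lambda/2})$. It thus maps a function satisfying \eqref{Z0} to a source of size $O(\alpha^{1/2}L^{-5\lambda/4})$. By Proposition \ref{Frozen}(a), such a source produces a solution of size $O(\alpha^{1/2}L^{-\lambda})$. A Neumann series therefore gives a solution $(Z^1,\pi^1)$ for this operator, with source $(F,0)$, and
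\begin{equation}\label{Z1}
\|\ZZ^1-\ZZ^0\|_X\lesssim\alpha^{1/2}L^{-\lambda}.
\end{equation}

\emph{Step 2: the outer correction.} Write $(Z,0)=\chi(y/R)(Z^1,\pi^1)+(Z^2,\pi^2)$. Then $\mathcal L(Z^2,\pi^2)$ is supported in $\{R\le|y|\le2R\}$, and it consists of terms of two kinds. In the first kind, a spatial derivative falls on the cut-off, and the result multiplies $Z^1$, $\dot Z^1$ or $\pi^1$. We bound these functions by Lemma \ref{Alg}(c). In the second kind, $\partial_t\chi(y/R)$ multiplies $\nabla Z^1$, and we use the decay contained in the norm of $X$. Altogether,
\[
\|\mathcal L(Z^2,\pi^2)\|_\B\lesssim\Gamma'R_0^{-1}L^{C_0-\lambda-\Gamma'} .
\]

By \eqref{Bb}, the restriction of $\Phi^s$ to $B_{4R}$ extends to a bi-Lipschitz map of $\R^3$ with constant $O(L^{C_0})$. On this ball, passing between the variables $y$ and $x$ thus costs only $L^{C_0}$. We apply Lemma \ref{Crude}, and then apply it again to \eqref{Comm}. This gives
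\begin{equation}\label{Z2}
\|\nabla_x(Z^2,\dot Z^2)\|_\B+\|\ZZ^2\|_{\B(B_{4R})}+|\ZZ^2|_*\le C(\Gamma)R_0^{-1}L^{C_0-\lambda}.
\end{equation}

Take $R_0$ large in terms of $\Gamma$. On $B_{4R}$, the matrix $\nabla u^s=\dot AA^{-1}$ is controlled by \eqref{Bb} and admissibility, without using $\Gamma$. We conclude, with constants independent of $\Gamma$, that
\begin{equation}\label{Incr}
\|\ZZ\|_{\B(B_{4R})}+|\ZZ|_*\lesssim L^{C_0-\lambda},\qquad
\|\nabla_xZ\|_\B+\|\nabla_x\dot Z-\nabla u^s\,\nabla_xZ\|_\B\lesssim L^{C_0-\lambda}.
\end{equation}

\emph{Step 3: improvement of \eqref{A}.} In this step we use the original variables and fix $t$. Let $L_{s'}=\max(1,\sigma^{s'}(T_n-t))$, and choose $s_t\in[0,s]$ with $\sigma^{s_t}\approx\sigma^s/L_s$. Then $L_{s'}\approx\sigma^{(s'-s_t)_+}$ for $s'\le s$.

The volume-preserving map $\Phi^s\circ(\Phi^{s'})^{-1}$ is the flow, in the parameter $s$, of the vector field $Z$. By \eqref{Incr}, the logarithm of its bi-Lipschitz constant is $O(1+(s_t-s')_+)$. Moreover,
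\[
\partial_s(\nabla u^s\circ\Phi^s)=(\nabla_x\dot Z-\nabla u^s\,\nabla_xZ)\circ\Phi^s .
\]
The logarithmic bound of Lemma \ref{Alg}(b) now gives
\[
\|\nabla u^s(t)\|_\B\lesssim1+s_t+\int_0^s\sigma^{s'}L_{s'}^{C_0-\lambda}\big(1+(s_t-s')_+\big)\,ds'\lesssim\sigma^{s_t}\approx\frac{\sigma^s}{L_s}.
\]
For large $\Gamma$, this improves \eqref{A}.

\emph{Step 4: improvement of \eqref{Bb}.} The matrix $A$ at level $s$ is its value at level $0$ plus the integral over $s'\le s$ of the increments $\nabla Z$. Each term is multiplied by the matrix $Q$ of \eqref{Nest}. Put $\tau=s-s'$. At a given time, the radius $R$ of level $s$ is at most $\sigma^{\Gamma'\tau}$ times that of level $s'$. So by \eqref{Nest}, the ball $B_{4R}$ of level $s$ lies inside the corresponding ball of level $s'$. It also lies inside $\{|y_{s'}|\le4Re^{-\tau/\alpha}\}$.

When the last radius is less than $1/8$, we use the Lipschitz bound contained in $|\ZZ|_*$. Otherwise we use the bound in $\B(B_{4R})$. Since $L_{s'}\ge\sigma^{-\tau}L_s$, the increments contribute to the first term of \eqref{Bb} at most a constant times
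\[
L^{C_0-\lambda}\int_0^\infty e^{C\tau}\min(1,Re^{-\tau/\alpha})\,d\tau\lesssim\alpha R^{C\alpha}(1+\log R)L^{C_0-\lambda}\le C(\Gamma,R_0)\,\alpha L^{-\lambda/2}.
\]

The seminorm $|\cdot|_*$ obeys the same bound, because the gradient gains a factor $e^{-\tau/\alpha}$. Here we use two facts. For $\tau\le\alpha$, a cut-off $\varphi(y_s)$ is a bounded multiple of a cut-off allowed at level $s'$. For $\tau\ge\alpha$, it is supported in $\{|y_{s'}|\le1/8\}$.

Since $L\lesssim\sigma^s$, Step 0 and the same argument bound the contribution of level $0$ by $C(\Gamma,R_0)(\alpha+C_\alpha\eps)L^{-\lambda/2}$. The estimates for $\dot A$ are identical. For small $\alpha$ and $\eps$ this improves \eqref{Bb}, and the continuity argument is closed.

\emph{Step 5: the equation for the history.} Evaluate $\nabla Z$ and $\nabla\dot Z$ at $y=0$. By \eqref{Z0}--\eqref{Z2}, they differ from the frozen response to $\partial_3\zeta_s$ by
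\[
O\big(\alpha^{1/2}+C(\Gamma)R_0^{-1}+C_\alpha\eps\big)L^{C_0-\lambda}.
\]
The derivative of $N_s$ supplies the term $\nabla\zeta_s(0)$ in \eqref{Seed}. By the choice of the profiles, $\partial_sg_s$ therefore differs from $c(s)V_{\kappa(s)}(g_s)$ by at most $\eta/2$ plus the error above, in the norm $\|\cdot\|_1$. Our choice of $R_0$, $\alpha$ and $\eps$ makes the total at most $\eta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Stab}]
Consider the set of $S$ such that the solutions $u^s$, $s\le S$, exist on the time intervals of their stages, and $(g_s)_{s\le S}$ is an $\eta$-trajectory. It contains $0$, by Step 0.

If it contains $S$, then Proposition \ref{Trap} gives $K$-admissibility up to $S$. By smooth dependence on the datum, existence and $2K$-admissibility persist slightly beyond $S$. Proposition \ref{PDE} then shows that the set extends beyond $S$. The set is also closed, because \eqref{A} gives uniform $C^{1,\alpha}$ bounds for bounded $s$. So it is all of $[0,\infty)$.

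Let $T=\lim T_n$. Then $|T-T_n|\le2\sigma^{-n-2}$, so every $u^s$ exists on $[-4,T]$. By \eqref{A},
\[
\|\nabla u^s(t)\|_{L^\infty}\lesssim\frac1{T-t}.
\]
The initial values of $u^s$ are bounded in $C^{1,\alpha}$ and converge to $u_*+w$ in $L^2$. By the $L^2$ stability estimate and interpolation, $u^s$ converges in $C^1$, uniformly on compact subintervals of $[-4,T)$. The limit is the solution $u$ with datum $u_*+w$, and it obeys the same bound.

Finally, the vorticity of $u^s$ at $\Phi^s(0,t)$ has length $(g_s)_{33}^{1/2}$. By admissibility, this is comparable to $1/(T-t)$ as soon as $\sigma^{-s}\le T-t$. Letting $s\to\infty$ completes the proof.
\end{proof}

\appendix
\section{Appendix: Product Rules and Singular Integrals}

The bounds in this appendix are of a classical type. See \cite{Peetre} for singular integrals on spaces defined by mean oscillation, and \cite{Vishik,BK} for logarithmic composition estimates.

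\begin{lemma}\label{Alg}
(a) The space $\B$ is invariant under dilations, and it contains $C^\gamma\cap L^q$ for $\gamma>0$ and $q<\infty$. Moreover,
\[
\|f_1f_2\|_\B\lesssim\|f_1\|_\B\|f_2\|_\B,\qquad\|f_1f_2\|_X\lesssim(\|f_1\|_\B+|f_1|_*)\|f_2\|_X .
\]
(b) If $\Phi$ is $M$-bi-Lipschitz, then $\|f\circ\Phi\|_\B\le M^3\|f\|_\B$. If $\Phi$ also preserves volume, then $\|f\circ\Phi\|_\B\lesssim(1+\log M)\|f\|_\B$.

\noindent(c) If $Z\in L^6$, then $\|Z\|_\B\lesssim\|\nabla Z\|_{L^2\cap L^\infty}$.
\end{lemma}

\begin{proof}
For $f\in C^\gamma\cap L^q$ with $q\ge2$, we have $\osc(f,r)\lesssim\min(r^\gamma,r^{-3/q})$. This gives the inclusion in (a) and, with the Sobolev inequality, part (c). The product rules follow from
\[
\osc(f_1f_2,r)\le\|f_1\|_{L^\infty}\osc(f_2,r)+\|f_2\|_{L^\infty}\osc(f_1,r).
\]
A change of variables gives $\osc(f\circ\Phi,r)\le M^3\osc(f,Mr)$.

Suppose that $\Phi$ preserves volume. Cover $\Phi(B_r(x))$ by the grid cubes of diameter $r/M$ that meet it. They lie in $\Phi(B_{2r}(x))$, so their total volume is at most $8|B_r|$. Compare the average of $f$ on each cube with its average on $B_{2Mr}(\Phi(x))$, through a chain of doubling balls. This gives
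\[
\osc(f\circ\Phi,r)\lesssim\int_{r/M}^{8Mr}\osc(f,r')\frac{dr'}{r'},
\]
and it remains to integrate in $r$.
\end{proof}

\begin{lemma}\label{CZ}
Let $\mathsf T$ be a Fourier multiplier, homogeneous of degree zero, whose symbol has norm at most $1$ in $C^{10}(S^2)$. Then $\|\mathsf Tf\|_\B\lesssim\|f\|_\B$ for $f\in\B\cap L^q$, $1<q<\infty$. Also $\|\mathsf Tf\|_X\lesssim\|f\|_X$.
\end{lemma}

\begin{proof}
Given a ball $B$ of radius $r$, subtract the average of $f$ on $2B$, and split the rest into its parts inside and outside $2B$. Use the $L^2$ bound for the first part and the gradient bound on the kernel for the second. This gives
\[
\osc(\mathsf Tf,r)\lesssim\sum_{j\ge1}j2^{-j}\osc(f,2^jr).
\]
The averages of $\mathsf Tf$ over large balls tend to zero, so $\|\mathsf Tf\|_{L^\infty}\lesssim\int\osc(\mathsf Tf,r)\,dr/r$. This proves the first claim.

Call an operator \emph{smoothing} if its kernel is $O(|x-y|^{-2})$ and the $x$-gradient of its kernel is $O(|x-y|^{-3})$. Such an operator maps $L^2\cap L^\infty$ into $L^6\cap C^{1/2}\subset\B$. The commutator of $\mathsf T$ with the uniformly Lipschitz function $R(1-\chi(\cdot/R))$ is smoothing. This controls the last term in the norm of $X$. For the seminorm $|\cdot|_*$, write
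\[
\varphi\,\partial_i\mathsf Tf=\mathsf T(\varphi\partial_if)+\mathsf T(f\partial_i\varphi)+[\varphi,\partial_i\mathsf T]f .
\]
Expand $\varphi(y)$ to first order at $x$. The last commutator then equals $\sum_j(\partial_j\varphi)\mathsf T_j$ plus a smoothing operator, where the $\mathsf T_j$ are multipliers of degree zero to which the first argument applies.
\end{proof}

\end{document}
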